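\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\bH}{\mathbf H}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

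\title{Level Lowering and Component Groups\\ over Imaginary Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be an imaginary quadratic field, and let $\p$ be a prime of $F$ above an odd split prime $p$. We prove Mazur's principle at $\p$ for the cohomology of Bianchi groups, torsion classes included. Suppose that $\ell\geq5$ is unramified in $F$ and that $\ell\nmid p(p^2-1)$. Under mild hypotheses on the residual representation, an eigenclass with $\ell$-power torsion coefficients and Iwahori level at $\p$ is $\p$-old exactly when its Galois representation is unramified at $\p$. The weight and the remaining level are preserved.

For a modular elliptic curve over $F$, this identifies the $\ell$-part of the order of the component group at $\p$ with the depth of the congruence between its newform and the old classes. The proof carries Mazur's principle from the interior of a $\mathrm{GU}(2,2)$ Shimura variety to its boundary, by a codimension estimate in completed homology.
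\end{abstract}

\section{Introduction}

Let $E$ be an elliptic curve over a number field $F$ with multiplicative reduction at a prime $\p\nmid\ell$, and let $\Phi_\p(E)$ be its geometric component group. By Tate's uniformization, $\ell^n$ divides $\#\Phi_\p(E)$ exactly when $E[\ell^n]$ is unramified at $\p$. Over $\Q$, the theorems of Mazur and Ribet \cite{Rib} turn divisibility by $\ell$ into a congruence with a form of lower level. Jarvis \cite{Jar} and Rajaei \cite{Raj} treated totally real fields, and Hamidi \cite{Ham} has recently related Mazur's principle to the surjectivity of maps between component groups. All of these arguments take place on Jacobians of modular or Shimura curves. When $F$ is imaginary quadratic, those curves are replaced by hyperbolic $3$-orbifolds, which have no Jacobian and no reduction modulo $\p$. Moreover, the expected class of lower level need not lift to characteristic zero. Can the level still be lowered?

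Level raising and Ihara's lemma are known in this setting \cite{CV,Klo}, and there are now modularity theorems for elliptic curves \cite{CN,OAI}. Level lowering has remained a conjecture. It is a hypothesis in the work of Cremona and Pacetti \cite{CP}, and it is part of the form of Serre's conjecture assumed in work on Fermat equations \cite{SS,Sah}. We prove the analogue of Mazur's principle.

From now on $F$ is imaginary quadratic, with complex conjugation $c$. Fix a prime $\ell\ge5$ unramified in $F$, and an odd prime $p=\p\bar\p$ split in $F$, with
\[
\ell\nmid p(p^2-1).
\]
Let $k$ be a sufficiently large finite field of characteristic $\ell$, and put $\OO=W(k)$. Let $U=\prod U_v\subset\GL_2(\widehat\OO_F)$ be an open subgroup such that $U_\p$ is maximal and $U_{\bar\p}$ is maximal or Iwahori. Let $Y_U$ be the associated Bianchi orbifold, and let $U_0(\p)\subset U$ be the subgroup of Iwahori level at $\p$. Let $S$ be a finite set of rational primes containing $\ell$, $p$ and the primes ramified in $F$, outside which $U$ is maximal. A \emph{weight} is a finite $\OO$-module $\sigma$ with a continuous action of $U_{S\setminus\{p\}}$. A class in $H^1(Y_{U_0(\p)},\sigma)$ is \emph{$\p$-old} if it lies in the sum of the images of the two degeneracy maps from $H^1(Y_U,\sigma)$.

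Let $\T^S$ be the $\OO$-algebra generated by the Hecke operators $T_v$ and $S_v^{\pm1}$ at the split primes $v$ outside $S$. A representation $\rho:G_F\to\GL_2(A)$ is \emph{attached} to a homomorphism $\T^S\to A$ if, for these $v$, it is unramified and geometric Frobenius has characteristic polynomial $X^2-T_vX+Nv\,S_v$. Write $\omega$ for the mod $\ell$ cyclotomic character. We impose three conditions on the residual representation $\bar\rho:G_F\to\GL_2(k)$.
\begin{enumerate}
\item[(H1)] The image of $\bar\rho$ contains a conjugate of $\SL_2(\mathbb F_\ell)$.
\item[(H2)] The conjugate $\bar\rho^{\,c}$ is not a twist of $\bar\rho$ by a character.
\item[(H3)] For $\lambda\mid\ell$, the restriction $\bar\rho|_{G_{F_\lambda}}$ is not a non-split extension $0\to\eta\to\bar\rho\to\eta\omega\to0$.
\end{enumerate}
Condition (H2) says that $\bar\rho$ does not come from $\Q$, even projectively. Condition (H3) holds for the $\ell$-torsion of every elliptic curve which is semistable above $\ell$.

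\begin{thm}[Level lowering]\label{main}
Let $f\in H^1(Y_{U_0(\p)},\sigma)$, and suppose that $A=\T^S/\mathrm{Ann}(f)$ is local with residue field $k$. Let $\rho:G_F\to\GL_2(A)$ be attached to $\T^S\to A$, and assume that its reduction satisfies \textup{(H1)--(H3)}. Then $f$ is $\p$-old if and only if $\rho$ is unramified at $\p$.
\end{thm}

There is no restriction on the weight or on the level at $\ell$, and $f$ need not lift to characteristic zero. The case $A=k$ gives the classical form of the statement.

\begin{cor}[Mazur's principle]\label{mazur}
Suppose that $\bar\rho$ satisfies \textup{(H1)--(H3)} and is attached to an eigenclass in $H^1(Y_{U_0(\p)},\sigma)$. If $\bar\rho$ is unramified at $\p$, then it is attached to an eigenclass in $H^1(Y_U,\sigma)$.
\end{cor}

The general case computes component groups.

\begin{cor}[Component groups and congruences]\label{comp}
Let $E/F$ be a modular elliptic curve of conductor $\mathfrak N$ which is multiplicative at $\p$ and semistable at $\bar\p$ and above $\ell$. Assume that $E[\ell]$ satisfies \textup{(H1)} and \textup{(H2)}. Let $f_E\in H^1(Y_0(\mathfrak N),\Z_\ell)$ be an eigenclass attached to $E$ and not divisible by $\ell$. Then, for every $n\ge1$,
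\[
\ell^n\mid\#\Phi_\p(E)\quad\Longleftrightarrow\quad f_E\bmod\ell^n\text{ is $\p$-old}.
\]
\end{cor}

If $E$ has no complex multiplication and is not geometrically isogenous to its conjugate, then (H1) and (H2) hold for all large $\ell$, by theorems of Serre and Faltings. Our results are the analogue of Mazur's principle and not of the whole of Ribet's theorem. We do not treat $p\equiv\pm1\pmod\ell$, primes of $F$ that are not split, or primes above $\ell$.

As in \cite{Sch,ACC}, we realize Bianchi classes in the boundary of a Shimura variety for $\mathrm{GU}(2,2)$. The residual Galois action on the cohomology of this variety has three constituents: two characters, and a twist $W$ of $\bar\rho\otimes\bar\rho^{\,c}$. Mazur's principle amounts to the exactness of a four-term complex
\[
0\longrightarrow M^-\longrightarrow M^+\xrightarrow{\ x\ }M^+\longrightarrow M^-\longrightarrow0
\]
of completed homology modules, in which $x$ is the monodromy at $\p$. The geometry of the special fibre at $p$ gives exactness on the part belonging to $W$. The Bianchi classes belong to the two characters, where it gives no information. However, it follows that the cohomology of the complex is supported where the four-dimensional Galois representation is reducible. We show that this locus has codimension at least $4$ over the Iwasawa algebra, while the complex has projective amplitude at most $4$. An Euler characteristic argument excludes the one remaining case.

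Several of the tools come from earlier work. Mazur's principle was studied on other unitary Shimura varieties by Helm \cite{Hel} and Boyer \cite{Boy}. Our input at $p$ is a theorem of Yang and Zhu \cite{YZ}, and our use of it follows Yang's approach to Ihara's lemma \cite{Yan}. The comparison of amplitude with codimension is that of Calegari--Geraghty \cite{CG} and Gee--Newton \cite{GN}. For the codimension estimate we use the infinitesimal characters of Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS}, Sorgdrager's method of taking symbols of Casimir elements \cite{Sor}, and a form of Laumon's isotropy argument \cite{Lau}.

The paper is organized as follows. Section~2 constructs the complex. Section~3 proves exactness on the part belonging to $W$. Section~4 bounds the reducible locus. Section~5 proves exactness in general and deduces the results above.

\section{Boundary cohomology and the monodromy complex}

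In this section we place the class $f$ in the completed homology of $\mathrm{GU}(2,2)$ and describe the Galois and Hecke actions there. Put $\DD=\OO[1/\ell]/\OO$. Let $\varepsilon$ be the $\ell$-adic cyclotomic character, and fix a geometric Frobenius element $\phi\in G_{F_\p}$.

\subsection{Bianchi cohomology and a twist}

For $B=k$ or $\DD$, put $\bH^j(B)=\varinjlim_{U'_S}H^j(Y_{U^SU'_S},B)$. Every maximal ideal of $\T^S$ in its support has a Galois representation \cite{Sch}, and is called non-Eisenstein if that representation is absolutely irreducible. At such an ideal the cohomology lies in degrees $1$ and $2$ and agrees with compactly supported cohomology. In particular, if $\m$ is the ideal of $\bar\rho$ and $\sigma^\vee=\Hom_\OO(\sigma,\DD)$, then
\begin{equation}\label{values}
H^1(Y_{U_0(\p)},\sigma)_\m=\Hom_{U_0(\p)_S}\bigl(\sigma^\vee,\bH^1(\DD)_\m\bigr),
\end{equation}
and similarly at level $U$.

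We also use Ihara's lemma \cite{CV,Klo}: at a non-Eisenstein ideal, the sum of the two degeneracy maps on $H^1(-,B)$ at a prime $\mathfrak q\mid p$ is injective. Indeed, a class in the kernel extends to a $\mathfrak q$-arithmetic group, so it dies at some deeper level by Serre's congruence subgroup theorem. But pullback to deeper level is injective, since $H^0$ vanishes.

Put
\[
\bar\rho_1=\bar\rho,\qquad\bar\rho_2=\bar\rho^{\,c,\vee}\omega^{-3},\qquad\tilde\rho=\bar\rho_1\oplus\bar\rho_2 .
\]
Let $\alpha,\beta$ be the eigenvalues of $\bar\rho_1(\phi)$, and $\gamma,\delta$ those of $\bar\rho_2(\phi)$. Theorem~\ref{main} is unaffected by enlarging $S$ or $k$, or by twisting by a finite order character unramified at $p$. We may therefore assume the following.
\begin{enumerate}
\item[(G1)] None of $\alpha/\gamma$, $\alpha/\delta$, $\beta/\gamma$, $\beta/\delta$ equals $1$ or $p^{\pm1}$, and $\alpha\beta\ne\gamma\delta$.
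\item[(G2)] There is a split prime $q\notin S$ with $q\equiv1\pmod\ell$, above which Frobenius has four distinct eigenvalues on $\tilde\rho$.
\end{enumerate}
To see this, note that the projective images of $G_{F(\mu_\ell)}$ under $\bar\rho_1$ and $\bar\rho_2$ are groups $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ over fields with at least $5$ elements. In each, fewer than half of the elements have a repeated eigenvalue. So we can choose $q$ such that each $\bar\rho_i$ separately has distinct eigenvalues. Now twist by $\chi\circ N_{F/\Q}$, where $\chi$ is a Dirichlet character of large prime order with $\chi(p),\chi(q)\neq0,1$. This scales the eigenvalues on $\bar\rho_1$ and on $\bar\rho_2$ by inverse factors, and gives both conditions.

\subsection{Completed homology}

Let $G=\mathrm{GU}(2,2)$ be the quasi-split unitary similitude group of $F/\Q$. Let $P$ be its Siegel parabolic, with Levi subgroup $L=\mathrm{Res}_{F/\Q}\GL_2\times\mathbb G_m$. We use $\p$ to identify $G(\Q_p)$ with $\GL_4(\Q_p)\times\Q_p^\times$.

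Choose a neat level $K=\prod K_v$ which is hyperspecial outside $S$, is an Iwahori subgroup $\Iw$ at $p$, and is pro-$v$ at the other primes $v\in S\setminus\{\ell\}$. At $\ell$, let $K_{\ell,m}$ be the principal congruence subgroup of level $\ell^m$, and take $K_\ell=K_{\ell,1}$. Let $X_m$ be the Shimura variety with level $K_{\ell,m}$ at $\ell$. It has complex dimension $4$, and its Borel--Serre boundary $\partial X_m$ is a closed $7$-manifold.

Put $\Lambda=\OO[[K_\ell]]$ and $\bar\Lambda=\Lambda/\ell$. The dimension of a finitely generated module $Q$ over $\bar\Lambda$, or over a power series ring over $\bar\Lambda$, is the degree of its Hilbert--Samuel polynomial. For a $\bar\Lambda$-module it is also the exponent of growth in $\ell^m$ of the $K_{\ell,m}$-coinvariants. The ring $\bar\Lambda$ is Auslander regular, and $\dim Q+\operatorname{grade}Q=17$ for $Q\neq0$; see \cite[Appendix A]{GN}.

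Extend $\m$ trivially to the factor $\mathbb G_m$ of $L$. Let $\n$ be its inverse image under the Satake map, in the Hecke algebra of $G$ at the split primes outside $S$. The Galois representation of $\n$ is $\tilde\rho$. Put
\[
M=\varprojlim_m H^4_c(X_m,\OO)_\n,\qquad\bar M=M/\ell M,\qquad\bH^j_\partial(B)=\varinjlim_m H^j(\partial X_m,B)_\n .
\]
Since $\tilde\rho$ has no one-dimensional constituent, only the Siegel stratum of the boundary contributes at $\n$; compare \cite[\S2.4]{ACC}. Its torus fibres contribute only $H^0$ in the limit, and $K_{S\setminus\{\ell\}}$ has pro-order prime to $\ell$. Thus
\begin{equation}\label{bdry}
\bH^j_\partial(B)=\bigoplus_{\m'}\Bigl(\Ind_{P(\Q_S)}^{G(\Q_S)}\bH^j_L(B)_{\m'}\Bigr)^{K_{S\setminus\{\ell\}}}.
\end{equation}
Here $\bH^j_L$ is the analogue of $\bH^j$ for $L$, and $\m'$ runs over the maximal ideals above $\n$. Their Galois representations are $\bar\rho_1$ and $\bar\rho_2$. In particular, $\bH^j_\partial(B)=0$ for $j\ne1,2$.

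\begin{lem}\label{homology}
\textup{(i)} The $\Lambda$-module $M$ is finitely generated, embeds in a free module, and has projective dimension at most $2$. For a coefficient system $V$ at $\ell$, one has $\Tor_j^\Lambda(V,M)=H^{4-j}_c(X_1,V)_\n$.

\textup{(ii)} For $j=1,2$, one has $\Tor^\Lambda_j(C^\infty(K_\ell,B),M)=\bH^{3-j}_\partial(B)$. The module $\Ext^j_{\bar\Lambda}(\bar M,\bar\Lambda)$ is Pontryagin dual to $\bH^{3-j}_\partial(k)$ and has dimension at most $13$.
\end{lem}

\begin{proof}
By (G2) and the vanishing theorem of Caraiani--Scholze \cite{CS}, in the form \cite[Theorem 1.3]{Kos}, we have $H^i(X_m,k)_\n=0$ for $i<4$ and $H^i_c(X_m,k)_\n=0$ for $i>4$. Let $C_c$ and $C$ be the minimal complexes of finite free $\Lambda$-modules which compute $\varprojlim H_c^*(X_m,\OO)_\n$ and $\varprojlim H^*(X_m,\OO)_\n$. Then $C$ lies in degrees $\ge4$. Also $C_c$ lies in degrees $2,3,4$, because $H^0(\partial X_1,k)_\n=0$.

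By Poincar\'e duality, the $j$-th cohomology of the cone of $C_c\to C$ is dual to $\bH^{7-j}_\partial(\DD)$, formed with the dual of $\n$. It therefore vanishes for $j\le4$. Hence $C_c$ is a resolution of $M=H^4(C)\subseteq C^4$, which proves (i).

The identifications in (ii) follow, since $H^i_c(X_m,B)_\n=H^{i-1}(\partial X_m,B)_\n$ for $i\le3$. Finally, $\dim G/P=4$ and $\dim L=9$, so \eqref{bdry} shows that the $K_{\ell,m}$-invariants of $\bH^j_\partial(k)$ have dimension $O(\ell^{13m})$.
\end{proof}

\subsection{The Galois action}

Let $V_\xi$ be an irreducible algebraic representation of $G$, and let $k_1>k_2>k_3>k_4$ be the associated Hodge--Tate weights at a fixed embedding of $F$. Call $\xi$ \emph{unbalanced} if $k_1+k_4\ne k_2+k_3$. For $\ell^{-1/(\ell-1)}<r<1$, let $D_r$ be the distribution algebra of $K_\ell$ of radius $r$. It is a domain, is flat over $\Lambda$, and contains the enveloping algebra \cite{ST}.

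\begin{lem}\label{classical}
\textup{(i)} The module $M_r=D_r\otimes_\Lambda M$ contains $M$ and embeds in $\prod_\xi\Hom(V_\xi,V_\xi\otimes_\Lambda M)$, where $\xi$ runs over the unbalanced weights.

\textup{(ii)} For unbalanced $\xi$, the space $\overline\Q_\ell\otimes V_\xi\otimes_\Lambda M$ is a direct sum of Galois and Hecke modules $r_\pi\otimes(\pi^\infty)^K$. Here $\pi$ is automorphic with cuspidal base change to $\GL_4/F$, and $r_\pi=\psi_\pi\otimes\wedge^2\rho_\pi$. The character $\psi_\pi$ is determined by the central character, and $\rho_\pi$ is a lift of $\tilde\rho$ satisfying full local--global compatibility at $\p$.
\end{lem}

\begin{proof}
(i) By flatness $M_r$ embeds in a free $D_r$-module, so it suffices to show that $D_r$ acts faithfully on the unbalanced $V_\xi$. Suppose that $\mu\in D_r$ kills them. Some nonzero central element $z$ of the enveloping algebra kills all the other $V_\xi$. Then $z\mu$ kills all algebraic functions. These are dense in the rigid analytic functions on $K_\ell$, so $z\mu=0$ and $\mu=0$.

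(ii) The rational boundary cohomology of $V_\xi$ at $\n$ is built from cuspidal Bianchi cohomology, with weights given by the partitions of $\{k_i\}$ into two pairs. A Bianchi cusp form requires the two pairs to have the same difference, so there is none. Our space is therefore interior cohomology, and decomposes according to discrete automorphic representations $\pi$.

By \cite{Shi}, $\pi$ has a base change, compatible at split primes, which is an isobaric sum of conjugate self-dual discrete representations. This gives $\rho_\pi$. If the base change were not cuspidal, then $\bar\rho_1$ would be reducible or a twist of its conjugate dual, contrary to (H1) and (H2). Purity and local--global compatibility now follow from \cite{Car}.

We claim that the Zariski closure of $\rho_\pi(G_F)$ contains $\SL_4$. If $\rho_\pi$ were reducible, conjugate duality would exchange its two constituents, and purity of their determinants would give $k_1+k_4=k_2+k_3$. The same equality would hold if $\rho_\pi$ were self-dual up to twist. By (H1) and (H2), $\rho_\pi$ is not induced from a quadratic extension. Nor is it induced from a quartic one, since $\bar\rho_1$ stays irreducible over solvable extensions. As the $k_i$ are distinct, $\rho_\pi$ is irreducible on every open subgroup. Every proper connected irreducible subgroup of $\SL_4$ preserves a bilinear form, so the claim follows.

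We finish with Nekov\'a\v r's argument \cite{Nek}. Let $H$ be the $\pi$-part of the cohomology. By the congruence relation \cite{Wed}, for a suitable $\psi_\pi$, every $g\in G_F$ satisfies on $H$ the characteristic polynomial of $r_\pi(g)$. The same holds on the Zariski closure $\mathcal G$ of the image of $G_F$ in $\GL(H)\times\GL(r_\pi)$. The kernel $\mathcal N$ of the second projection is therefore unipotent. Choose a Levi subgroup of $\mathcal G$. Its derived group is $\mathrm{SO}_6$, and its weights on $H$ are among those of $r_\pi$. So $H$ is a multiple of $r_\pi$ as a representation of that subgroup. If $\mathcal N\ne1$, then $\mathrm{Lie}\,\mathcal N\subseteq\End(H)$ has a vector of weight zero. There is then a non-semisimple element $gu\in\mathcal G$ for which $r_\pi(gu)$ has distinct eigenvalues, contradicting the congruence relation. Thus $\mathcal N=1$.
\end{proof}

Let $\T\subseteq\End_\Lambda(M)$ be the closed subalgebra generated by the Hecke operators at split primes outside $S$. By Lemma~\ref{classical} it is reduced, and the $\tr\rho_\pi$ and $\psi_\pi$ interpolate to a $\T$-valued pseudocharacter and a character $\psi$. In particular, $\T$ is a complete local Noetherian ring. By \cite[Theorem 1.4.4]{BC}, we can choose bases so that the $\rho_\pi$ assemble into
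\[
\boldsymbol\rho(g)=\begin{pmatrix}\mathsf a(g)&\mathsf b(g)\\ \mathsf c(g)&\mathsf d(g)\end{pmatrix},\qquad\mathsf a(g),\mathsf d(g)\in\GL_2(\T).
\]
The entries of $\mathsf b$ and $\mathsf c$ span $\T$-modules $\mathcal B$ and $\mathcal C$ whose product is an ideal $I$ of $\T$. It is the smallest ideal modulo which $\tr\boldsymbol\rho$ is a sum of traces of lifts of $\bar\rho_1$ and $\bar\rho_2$. Such lifts are unique, and are given by $\mathsf a$ and $\mathsf d$ \cite[Proposition 1.5.1]{BC}. By (G1) we may take $\boldsymbol\rho(\phi)$ block diagonal. We take each block diagonal when its residual eigenvalues are distinct.

Let $\mathcal E$ be the $\T$-algebra generated by the image of $\psi\otimes\wedge^2\boldsymbol\rho$. It acts on $M$ by Lemma~\ref{classical}. By (G1), polynomials in $\phi$ give a decomposition $1=e_1+e_W+e_2$ in $\mathcal E$, corresponding to the residual constituents
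\[
\bar\psi\det\bar\rho_1,\qquad W=\bar\psi\otimes\bar\rho_1\otimes\bar\rho_2,\qquad\bar\psi\det\bar\rho_2 .
\]

\begin{lem}\label{gma}
\textup{(i)} We have $e_W\mathcal Ee_W=M_4(\T)$.

\textup{(ii)} Every $\mathcal E$-module killed by $e_W$ is killed by $I$.

\textup{(iii)} We have $e_WH^i_c(X_1,k)_\n=0$ for $i\ne4$. Hence $e_WM$ is free over $\Lambda$.
\end{lem}

\begin{proof}
(i) The representation $W$ is semisimple, by Serre's theorem on tensor products. By (H1) and (H2), the representations $\mathrm{ad}^0\bar\rho_i$ are absolutely irreducible and non-isomorphic. So $W$ has only scalar endomorphisms and is absolutely irreducible. The entries of the middle block of $\wedge^2\boldsymbol\rho(g)$ lie in $\T$, and we conclude by Burnside's theorem and Nakayama's lemma.

(ii) Up to sign, the entries of $e_1(\wedge^2\boldsymbol\rho)e_W$ are those of $\mathrm{adj}(\mathsf a)\,\mathsf b$, and the entries of $e_W(\wedge^2\boldsymbol\rho)e_1$ are those of $\mathsf c\,\mathrm{adj}(\mathsf a)$. They span $\mathcal B$ and $\mathcal C$, since $\mathsf a$ is invertible. By (i), $Ie_1\subseteq\mathcal Ee_W\mathcal E$. The same argument applies to $e_2$.

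(iii) For $i<4$ the group is boundary cohomology. Only the Siegel stratum contributes, and it lies over the zero-dimensional cusps of the minimal compactification. Over those cusps, a toroidal compactification is stratified by tori which split over $F^{\mathrm{ab}}$. So all Galois composition factors are characters; see also \cite{Pin}. By (i), $e_W$ kills them. Freeness follows from Lemma~\ref{homology}(i).
\end{proof}

\subsection{Monodromy and the Iwahori--Hecke algebra}

Let $R\subseteq\{1,2\}$ be the set of $i$ for which the eigenvalues of $\bar\rho_i(\phi)$ have ratio $p^{\pm1}$. Order them so that $\beta=p\alpha$ if $1\in R$, and $\delta=p\gamma$ if $2\in R$. Inertia at $\p$ acts on $\boldsymbol\rho$ unipotently, through a monodromy operator $N$ with $\phi N\phi^{-1}=p^{-1}N$. By (G1) and $p^2\ne1$ in $k$,
\[
N=x_1E_{12}+x_2E_{34},\qquad x_i\in\T,\qquad x_i=0\ \text{ if }i\notin R .
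\]

The centre of the Iwahori--Hecke algebra of $G(\Q_p)$ acts on $M$ through $\T$, by way of $\psi(\phi)$ and the characteristic polynomial of $\boldsymbol\rho(\phi)$. Let $\HH$ be the completion of this algebra at the resulting maximal ideal of the centre. Let $e\in\HH$ be the idempotent on which the first two Bernstein parameters reduce to $\{\alpha,\beta\}$. By (G1) the intertwiners between the two blocks are invertible. Hence $e\HH e$ is the completed Iwahori--Hecke algebra of $L(\Q_p)$ \cite{Lus}. Apart from a central factor it is $\HH_1\widehat\otimes\HH_2$, with one term for each $\GL_2$. For a smooth representation $\Pi$, the module $e\Pi^{\Iw}$ is the corresponding part of the Jacquet module.

Let $Z_i$ be the centre of $\HH_i$. If $i\notin R$, then $\HH_i\cong M_2(Z_i)$. If $i\in R$, the Bernstein presentation gives
\[
\HH_i\cong\begin{pmatrix}Z_i&Z_i\\ y_iZ_i&Z_i\end{pmatrix},
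\]
where $y_i=0$ is the equation saying that the two parameters have ratio $p$. There are then two simple modules, both one-dimensional: a Steinberg module and a spherical one. Let $e_i^+$ and $e_i^-$ be the diagonal idempotents which act nontrivially on the first and on the second, respectively. Let $\iota_i$ and $\kappa_i$ generate $e_i^+\HH_ie_i^-$ and $e_i^-\HH_ie_i^+$, with both products equal to $y_i$. The idempotent $e_i^-$ is conjugate to the spherical idempotent. So the old part of an $\HH_i$-module $Q$ is $e_i^-Q\oplus\iota_ie_i^-Q$.

If $x_i$ is nonzero at $\pi$, then the $i$-th factor of $\pi_p$ is Steinberg. Hence $x_ie_i^-M=0$. Suppose that $1\in R$, drop the index $1$, and put $M^\pm=e^\pm M$. We obtain the \emph{monodromy complex}
\begin{equation}\label{complex}
\mathcal M^\bullet=\bigl[\,M^-\xrightarrow{\ \iota\ }M^+\xrightarrow{\ x\ }M^+\xrightarrow{\ \kappa\ }M^-\,\bigr],
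\end{equation}
placed in degrees $-3,\dots,0$. Its maps commute with $\Lambda$ and $\mathcal E$.

\begin{lem}\label{ihara}
For $j=1,2$,
\[
e\bH^j_\partial(B)=\bigoplus_{\m'}\Bigl(\Ind_{P(\Q_{S\setminus\{p\}})}^{G(\Q_{S\setminus\{p\}})}\bH^j_L(B)_{\m'}^{\Iw\cap L}\Bigr)^{K_{S\setminus\{\ell,p\}}}.
\]
Up to an unramified twist and duality, $\HH_1$ acts through $\GL_2(F_\p)$ on the terms with representation $\bar\rho_1$, and through $\GL_2(F_{\bar\p})$ on the others. If $1\in R$, then $\iota:e^-\bH^1_\partial(k)\to e^+\bH^1_\partial(k)$ is injective and $\kappa:e^+\bH^2_\partial(k)\to e^-\bH^2_\partial(k)$ is surjective.
\end{lem}

\begin{proof}
By Lemma~\ref{homology}(ii), the residual Bernstein parameters on $\bH^j_\partial$ are $\alpha,\beta,\gamma,\delta$. So those on the term $\m'$ of \eqref{bdry} are a partition of these four numbers into two pairs. The product of the first pair is given by the central character, and is therefore $\alpha\beta$ or $\gamma\delta$, according as $\m'$ belongs to $\bar\rho_1$ or $\bar\rho_2$. By (G1) this determines the partition. Hence exactly one term in the geometric lemma for the Jacquet module survives multiplication by $e$. This proves the first two assertions.

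If $\iota$ had a kernel on a Bianchi group $H^1$, that group would contain the one-dimensional spherical module. A vector in this module is a spherical eigenvector of the Atkin--Lehner element, and so gives an element of the kernel in Ihara's lemma. Likewise, a cokernel of $\kappa$ on $H^2$ would give a one-dimensional spherical quotient, and hence such a submodule of $H^1$ by Poincar\'e duality. The lemma follows because direct limits, induction and the indicated invariants are exact.
\end{proof}

\section{Mazur's principle on the middle constituent}

The purpose of this section is to prove the following statement. We assume throughout that $1\in R$.

\begin{thm}\label{middle}
The complex $e_W\mathcal M^\bullet/\ell$ is exact.
\end{thm}

We first recall the result of Yang and Zhu. Let $\mathcal X$ be the stack over $\bar k$ of pairs $(s,N)$ modulo conjugation, where $s\in\GL_4\times\mathbb G_m$, $N$ is nilpotent, and $sNs^{-1}=p^{-1}N$. Let $\VV$ be its tautological bundle of rank $4$. The coherent Springer sheaf $\mathcal S$ is the direct image of the structure sheaf of the derived stack of such pairs with a stable full flag. Its endomorphism ring is the Iwahori--Hecke algebra, with the invariant functions of $s$ as centre \cite[Corollary 1.9]{Zhu}.

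Since $p>2$ and $\ell>4$, \cite[Theorem 1.10]{YZ} applies. It gives an ind-coherent sheaf $\mathcal I$, with an action of the Hecke operators away from $p$, and an isomorphism
\begin{equation}\label{yz}
R\Gamma_c(X_1,\bar k)[4]\simeq\mathrm{RHom}\bigl(\mathcal S,\ \wedge^2\VV\otimes\mathcal L\otimes\mathcal I\bigr).
\end{equation}
Here the line bundle $\mathcal L$ accounts for $\psi$. The isomorphism is equivariant for the Hecke operators away from $p$, for the Iwahori--Hecke algebra, and for the Weil group at $p$. The Weil group acts on the right through its tautological action on $\wedge^2\VV\otimes\mathcal L$.

\begin{proof}[Proof of Theorem~\ref{middle}]
Put $H=e\,e_WH^4_c(X_1,\bar k)_\n$. By Lemma~\ref{gma}(iii), it suffices to prove exactness on $H$. By Lemma~\ref{gma}(i), $H=(k^2\otimes k^2)\otimes H_0$ for a Hecke module $H_0$. Frobenius acts by $\psi(\phi)\,\mathsf a(\phi)\otimes\mathsf d(\phi)$, and monodromy acts by
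\begin{equation}\label{galoisN}
x_1\,E_{12}\otimes1+x_2\,1\otimes E_{12}.
\end{equation}
For $T\subseteq R$, let $e^T$ be the product of the $e_i^-$ for $i\in T$ and the $e_i^+$ for $i\in R\setminus T$. If $2\notin R$, multiply also by a rank one idempotent of $\HH_2$. These idempotents are primitive. Put $H_0^T=e^TH_0$. We must show that
\begin{equation}\label{goal}
0\to H_0^{T\cup\{1\}}\xrightarrow{\iota_1}H_0^T\xrightarrow{x_1}H_0^T\xrightarrow{\kappa_1}H_0^{T\cup\{1\}}\to0
\end{equation}
is exact whenever $1\notin T$.

\emph{The Springer sheaf.} Pass to the completion $Z$ of the centre. Then $\VV=\VV_\alpha\oplus\VV_\beta\oplus\VV'$ according to the eigenvalues of $s$, and $\VV'=\VV_\gamma\oplus\VV_\delta$ if $2\in R$. The only possible nonzero components of $N$ are $\nu_1:\VV_\beta\to\VV_\alpha$ and, if $2\in R$, $\nu_2:\VV_\delta\to\VV_\gamma$. The stack $\mathcal X$ is cut out in a regular stack by the equations $\nu_iy_i=0$ for $i\in R$. Let $\mathcal S_T$ be the structure sheaf of the locus where $\nu_i=0$ for $i\in T$.

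A stable flag amounts to an ordering of the eigenvalues, together with a stable line in $\VV'$ when $\gamma=\delta$. It forces $\nu_i=0$ for one of the two orders of the $i$-th pair, and imposes nothing on $\nu_i$ for the other. The equations form regular sequences, so there is no derived structure. The choice of a stable line gives a flat double cover whose direct image is free of rank $2$. Hence $\mathcal S$ is a direct sum of copies of the $\mathcal S_T$. Moreover, $\Hom(\mathcal S_T,\mathcal S_{T'})$ is free of rank one over $Z$, generated by $\prod_{i\in T\setminus T'}y_i$.

By the Krull--Schmidt theorem, each $e^T$ cuts out one of these sheaves. The composite of generating maps from $\mathcal S_T$ to $\mathcal S_{T'}$ and back is $\prod_{i\in T\triangle T'}y_i$, and the same formula holds in $\HH$ for $e^T$ and $e^{T'}$. So there is a fixed $T_0\subseteq R$ such that $e^T$ cuts out $\mathcal S_{T\triangle T_0}$. Up to units, $\iota_i$ and $\kappa_i$ are induced by the generating maps.

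\emph{The exact sequences.} For $1\notin T$ there is an exact sequence of sheaves
\[
0\to\mathcal S_{T\cup\{1\}}\otimes\VV_\alpha^\vee\xrightarrow{y_1}\mathcal S_T\otimes\VV_\alpha^\vee\xrightarrow{\nu_1}\mathcal S_T\otimes\VV_\beta^\vee\to\mathcal S_{T\cup\{1\}}\otimes\VV_\beta^\vee\to0 .
\]
For a summand $\mathcal W$ of $(\VV_\alpha\oplus\VV_\beta)\otimes\VV'$, put $h_T(\mathcal W)=\mathrm{RHom}(\mathcal S_T,\mathcal W\otimes\mathcal L\otimes\mathcal I)_\n$. By \eqref{yz} and (G1), this is a summand of $e_WR\Gamma_c(X_1,\bar k)_\n[4]$. It lies in degree $0$ by Lemma~\ref{gma}(iii). For each summand $\mathcal U$ of $\VV'$ we therefore obtain an exact sequence
\begin{equation}\label{four}
0\to h_{T\cup\{1\}}(\VV_\beta\otimes\mathcal U)\to h_T(\VV_\beta\otimes\mathcal U)\xrightarrow{\nu_1}h_T(\VV_\alpha\otimes\mathcal U)\to h_{T\cup\{1\}}(\VV_\alpha\otimes\mathcal U)\to0 .
\end{equation}
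If $2\in R$, there are similar sequences for $\nu_2$.

Call $\VV_\beta\otimes\VV'$ the \emph{top} summand if $2\notin R$, and $\VV_\beta\otimes\VV_\delta$ if $2\in R$. Define the \emph{bottom} summand likewise, using $\alpha$ and $\gamma$. Neither shares a Frobenius eigenvalue with its complement. So the top and bottom parts of $H$ are sums of generalized eigenspaces of $\phi$, and each is a direct sum of copies of $H_0$. The first map of \eqref{four} on the top part, and the last map on the bottom part, thus give injections and surjections between the spaces $H_0^T$.

Suppose that $i\in T_0$. Then for $i\notin T$ the map $\kappa_i:H_0^T\to H_0^{T\cup\{i\}}$ is injective, and $\iota_i$ is surjective. But $\dim H_0^T\ge\dim H_0^{T\cup\{i\}}$. Indeed, these dimensions are the ranks of free $\Lambda$-modules, and can be compared in an unbalanced weight, where each factor of $\pi_p$ is either Steinberg or a full principal series. So both maps are bijective. As $y_i$ is nilpotent on $H_0$, we get $H_0=0$.

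We may therefore assume that $T_0=\emptyset$. Then all the $\iota_i$ are injective and all the $\kappa_i$ are surjective. By counting dimensions in \eqref{goal}, it remains to prove that $\ker(x_1|H_0^T)$ is the image of $\iota_1$.

\emph{Comparison of the monodromy operators.} First let $T=R\setminus\{1\}$. Then $\nu_2$ and $x_2$ both act by zero. Compute the kernel of monodromy on the top part, once by \eqref{four} and once by \eqref{galoisN}. The two answers are the image of $\iota_1$ and the kernel of $x_1$, as required.

There remains the case $R=\{1,2\}$ and $T=\emptyset$. Here the square of monodromy is $2\nu_2\nu_1$. Suppose that it kills an element $h$ of the top part. Then $\nu_1h=\iota_2h'$ for some $h'$, and $\kappa_1h'=0$ because $\iota_2$ is injective. So $h'=\nu_1h''$, and $h-\iota_2h''$ lies in the image of $\iota_1$. By \eqref{galoisN}, this shows that
\[
\ker(x_1x_2|H_0^\emptyset)\subseteq\iota_1H_0^{\{1\}}+\iota_2H_0^{\{2\}}.
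\]
If now $x_1h=0$, write $h=\iota_1h_1+\iota_2h_2$. Then $x_1h_2=0$. By the previous case $h_2$ lies in the image of $\iota_1$, and hence so does $h$.
\end{proof}

\section{The dimension of the reducible locus}

Here we prove that the part of $\bar M$ on which $\boldsymbol\rho$ is reducible has codimension at least $4$.

\begin{thm}\label{reducible}
We have $\dim\bar M/I\bar M\le13$.
\end{thm}

For $\lambda\mid\ell$, write $G_\lambda=G_{F_\lambda}$, and write $G_\lambda^u$ for its upper ramification groups. Now fix the place $\lambda$ determined by our embedding of $F$. For $u$ so large that $\tilde\rho$ is trivial on $G_\lambda^u$, put
\[
J_u=\bigl(\ell,\ \tr\boldsymbol\rho(g)-4:\ g\in G_\lambda^u\bigr)\subset\T .
\]
We shall show that $\dim M/J_uM\le7$, and that passing from $\bar M/I\bar M$ to its quotient by $J_u$ lowers the dimension by at most $6$. Two lemmas are needed. Valuations are normalized by $v(\ell)=1$.

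\subsection{Sen weights and nilpotent pencils}

\begin{lem}\label{sen}
Fix $u$ and $v_0>0$. There is a constant $C$ with the following property. Let $\OO'$ be the ring of integers of a finite extension of $\Q_\ell$, and let $V$ be a free $\OO'$-module of rank $4$ with a continuous action of $G_\lambda$. If $v(\tr(g)-4)\ge v_0$ for all $g\in G_\lambda^u$, then the Sen weights of $V$ have absolute value at most $C$.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the augmentation ideal of $\OO'[G_\lambda^u]$. Its elements have traces of valuation at least $v_0$. Since $\ell>4$, Newton's identities and the Cayley--Hamilton theorem show that their fourth powers have entries of valuation at least $v_0$. By the Nagata--Higman theorem, so do all elements of $\mathfrak a^{15}$. Hence $(\mathfrak a,\ell)^nV\subseteq\ell^3V$ for some $n$ depending only on $v_0$.

Let $F'/F_\lambda$ be the extension cut out by $V/\ell^3V$. It is obtained from a Galois extension with trivial $u$-th ramification group by at most $n$ successive elementary abelian $\ell$-extensions. Each of these has different of valuation at most $3$. For an extension of $F_\lambda$ with group $\Gamma$, the valuation of the different is $\int_{-1}^\infty(1-|\Gamma^s|^{-1})\,ds$. This formula bounds first the different of $F'/F_\lambda$, and then its upper ramification breaks, in terms of $u$ and $v_0$. As in \cite[\S3.2]{Tat}, it also gives a field $F_0=F_\lambda(\mu_{\ell^{m}})$, depending only on $u$ and $v_0$, such that the different of $F'F_0/F_0$ divides $\ell$.

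Put $V'=V\otimes_{\Z_\ell}\OO_{F'F_0}$. For $z\in V'$ put $\Sigma(z)=\sum_\tau\tau z$, where $\tau$ runs over representatives in $G_{F_0}$ of $\mathrm{Gal}(F'F_0/F_0)$, including $1$. Each $\Sigma(z)$ is fixed by $G_{F_0}$ modulo $\ell^3V'$. If $(a_j)$ is a basis of $\OO_{F'F_0}$ over $\OO_{F_0}$ and $(a_j^*)$ is the trace-dual basis, then $\sum_ja_j^*\,\Sigma(a_jz)=z$. So the span of the $\Sigma(z)$ contains $\ell V'$. In a basis of this span chosen among the $\Sigma(z)$, the cocycle of $G_{F_0}$ is congruent to $1$ modulo $\ell^2$.

Now apply the Tate--Sen method \cite[Proposition 3.2.6]{BeC}, whose constants do not depend on the rank. It descends this cocycle to a layer $F_1$ of the cyclotomic tower which depends only on $F_0$. Moreover, a generator $g$ of $\mathrm{Gal}(F_1(\mu_{\ell^\infty})/F_1)$ acts by a matrix $U_g$ with $v(U_g-1)>1/(\ell-1)$. The Sen operator is $\log U_g/\log\varepsilon(g)$, and its norm is at most $|\log\varepsilon(g)|^{-1}$.
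\end{proof}

Let $\mathfrak u$ be the Lie algebra of the unitary group over $\Z_\ell$. The trace form identifies $\mathfrak u^*\otimes\bar k$ with $\mathfrak{gl}_4(\bar k)$. Let $\Fr$ be the Frobenius of the $\mathbb F_\ell$-structure. It preserves the Jordan type of nilpotent matrices.

\begin{lem}\label{pencil}
The variety of all $Y\in\mathfrak{gl}_4(\bar k)$ such that $Y+u\,\Fr(Y)$ is nilpotent for every $u\in\bar k$ has dimension at most $6$.
\end{lem}

\begin{proof}
Let $\mathsf k$ be a finitely generated field over $\bar k$, let $n\in M_4(\mathsf k)$ be nilpotent, and let $\partial$ be a $\bar k$-derivation of $\mathsf k$. Since $n$ is conjugate to a constant matrix, $\partial n=[a,n]$ for some $a$. Put $\theta_n(\partial)=\tr(na)$. This does not depend on $a$, because the product of $n$ with a matrix commuting with it is nilpotent. Up to sign, $d\theta_n$ is the pullback of the Kirillov form, which is nondegenerate on $[\mathfrak{gl}_4,n]$.

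We claim that if $n'=g^{-1}ng$ is strictly upper triangular, then
\begin{equation}\label{theta}
\theta_n(\partial)=\tr(n\,\partial g\,g^{-1}).
\end{equation}
The difference of the two sides is $\theta_{n'}(\partial)$. If $[h,n']=n'$ for an upper triangular $h$, then $\theta_{n'}(\partial)=-\tr(h\,\partial n')=0$. So it suffices to find such an $h$. If $n'_{12}\ne0$, conjugation by an upper unipotent matrix reduces the support of $n'$ to a subset of $\{12,23,34\}$ or of $\{12,24,34\}$, and then a diagonal $h$ exists. The case $n'_{34}\neq0$ is symmetric. If $n'_{12}=n'_{34}=0$, take $h=\mathrm{diag}(1,1,0,0)$.

Suppose next that $n(u)=n_0+un_\infty$ is nilpotent over $\mathsf k(u)$, and set $\partial u=0$. A flag which triangularizes $n(u)$ extends over all of $\mathbb P^1_{\mathsf k}$. So in \eqref{theta} we may choose $g$ regular and invertible at any given point. Thus $\theta_{n(u)}(\partial)$ is a polynomial in $u$ of degree at most one, compatible with specialization at $0$, $1$ and $\infty$. It follows that
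\begin{equation}\label{additive}
\theta_{n_0+n_\infty}=\theta_{n_0}+\theta_{n_\infty}.
\end{equation}

Let $\mathcal Z$ be an irreducible component of our variety, and let $\mathsf k$ be the function field of $\GL_4\times\mathcal Z$, with generic point $(g,Y)$. Take $n_0=gYg^{-1}$ and $n_\infty=g\,\Fr(Y)g^{-1}$. Their orbits have the same dimension $D$. By \eqref{additive}, the vectors $(\partial n_0,\partial n_\infty,\partial(n_0+n_\infty))$ form an isotropic subspace of
\[
[\mathfrak{gl}_4,n_0]\oplus[\mathfrak{gl}_4,n_\infty]\oplus[\mathfrak{gl}_4,n_0+n_\infty],
\]
where the last Kirillov form is taken with the opposite sign. This subspace has dimension at most $D+6$. The derivations along $\GL_4$ map onto $[\mathfrak{gl}_4,n_\infty]$. Those along $\mathcal Z$ kill $n_\infty$, whose entries involve only $\ell$-th powers of the coordinates of $Y$, and they map injectively to the first summand. Hence $D+\dim\mathcal Z\le D+6$.
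\end{proof}

\subsection{The locus of bounded ramification}

\begin{prop}\label{gk}
We have $\dim M/J_uM\le7$.
\end{prop}

\begin{proof}
\emph{The infinitesimal character.} For $1\le i\le4$, let $z_i$ be the central element of the enveloping algebra of $\mathfrak u\otimes\OO$ whose eigenvalue in weight $\xi$ is the $i$-th elementary symmetric function of $k_1,\dots,k_4$. Its leading term $P_i$ is, up to sign, the $i$-th coefficient of the characteristic polynomial. The same symmetric function of the Sen weights is a rigid analytic function $\zeta_i$ on the generic fibre of $\mathrm{Spf}\,\T$ \cite{DPS,PQ}. It acts on $M_r$, since the maximal ideal of $\T$ acts topologically nilpotently. By Lemma~\ref{classical},
\begin{equation}\label{inf}
z_i=\zeta_i\quad\text{on }M_r .
\end{equation}

\emph{A uniform graded module.} Write $J_u=(\ell,t_1,\dots,t_n)$. Let $\mathcal R=\Lambda[[t_1,\dots,t_n]]$, with the $t_j$ now regarded as variables, and choose a presentation $M=\mathcal R^{n'}/\mathcal K$. Choose a basis $(\mathfrak x_j)$ of $\mathrm{Lie}\,G=\mathfrak u\oplus\Z_\ell$ adapted to this decomposition, and put $b_j=\exp(\ell\mathfrak x_j)-1\in\Lambda$. Every element of $\mathcal R^{n'}$ has a unique expansion in monomials $\ell^it^{\mathbf j}b^{\mathbf k}$ times basis vectors, with Teichm\"uller coefficients. Its \emph{initial form} is the sum of the terms for which $(i,|\mathbf j|,|\mathbf k|)$ is lexicographically least. We view it in $k[\epsilon,t,Y]^{n'}$, with $\epsilon$ standing for $\ell$ and $Y_j$ for $b_j$.

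Let $\mathfrak I$ be the submodule generated by the initial forms of the elements of $\mathcal K$. Since $M$ has no $\ell$-torsion, $\mathfrak I$ is generated by the initial forms of finitely many $f_j\in\mathcal K$ that are not divisible by $\ell$. These forms do not involve $\epsilon$. For parameters $n_0$ and $a$, consider the valuation
\[
w(b_j)=1,\qquad w(t_j)=a,\qquad w(\ell)=n_0a .
\]
By \cite{ST}, $\gr_w\mathcal R=k[\epsilon,t,Y]$. Fix $n_0$ so large that, for every $a\ge n_0$, the $w$-symbol of each $f_j$ is its initial form.

Choose a set of monomials spanning a complement of $\mathfrak I$. Successive approximation writes any $f\in\mathcal K$ as $\sum a_jf_j+h$, where $w(a_jf_j)\ge w(f)$ and $h$ involves only the chosen monomials. Then $h\in\mathcal K$. If $h\ne0$, its initial form would lie both in $\mathfrak I$ and in the complement. So $h=0$, and for all $a\geq n_0$ we get
\begin{equation}\label{graded}
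\gr_wM=k[\epsilon,t,Y]^{n'}/\mathfrak I,\qquad\gr_wM/(t)=\gr(M/J_uM)[\epsilon].
\end{equation}
In particular, $\gr_wM$ has no $\epsilon$-torsion.

\emph{Symbols.} For large $m$, choose $a$ so that $w(\ell)=\ell^{m+1}-\ell^m$. Let $\widehat M$ be the completion of $M[1/\ell]$ for the quotient norm, scaled so that $|\ell|=\ell^{-1}$. It is a Banach module over $D_r$, where $r=\ell^{-1/w(\ell)}$, and the image of $M_r$ in it is dense. The algebra $\T$ acts with norm at most $1$, its maximal ideal acts topologically nilpotently, and each $t_j$ has norm at most $\ell^{-1/n_0}$. So $\zeta_i$ acts through the ring of an affinoid on which $v(t_j)\ge1/n_0$. By Lemma~\ref{sen} and \eqref{inf}, the spectral radius of $z_i$ on $\widehat M$ is bounded independently of $m$.

On the other hand, the series $\ell\mathfrak x_j=\log(1+b_j)$ has exactly two terms of least valuation, those of degrees $\ell^m$ and $\ell^{m+1}$. It follows that the symbol of $z_i$ in $\gr D_r$ is a power of $\epsilon$ times
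\begin{equation}\label{symbol}
P_i\bigl(\Fr^mY+\epsilon^{-1}\Fr^{m+1}Y\bigr),
\end{equation}
and that the norm of $z_i$ in $D_r$ tends to infinity with $m$. For large $m$ this norm exceeds the spectral radius of $z_i$ on $\widehat M$. Then \eqref{symbol} acts nilpotently on $\gr\widehat M=(\gr_wM)[\epsilon^{-1}]$.

By \eqref{graded}, every coefficient of \eqref{symbol}, as a polynomial in $\epsilon^{-1}$, vanishes on the support of $\gr(M/J_uM)$. So $\Fr^m$ maps this support into the product of the variety of Lemma~\ref{pencil} with the line coming from the summand $\Z_\ell$. Its dimension is at most $7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reducible}]
Put $B=\T/(I,\ell)$. Over $B$ we have representations $\rho_1$ and $\rho_2\cong\rho_1^{c,\vee}\omega^{-3}$ with $\tr\boldsymbol\rho=\tr\rho_1+\tr\rho_2$. For a place $\lambda'\mid\ell$, put $d=[F_{\lambda'}:\Q_\ell]$. We claim that there is an ideal $\mathfrak b\subset B$ such that $\tr\rho_1\equiv2\pmod{\mathfrak b}$ on $G^u_{\lambda'}$ for large $u$, and
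\[
\dim Q/\mathfrak bQ\ge\dim Q-3d
\]
for every quotient $Q$ of $\bar M/I\bar M$ as a module over $B\otimes\bar\Lambda$. Granting this, apply it successively at the places above $\ell$, whose degrees add up to $2$. The resulting quotient is killed by $J_u$ for large $u$. So $\dim\bar M/I\bar M\le6+7$ by Proposition~\ref{gk}.

To prove the claim, recall that killing one central element of the maximal ideal lowers dimension by at most one. By local duality and (H3), either $H^2(G_{\lambda'},\mathrm{ad}\,\bar\rho)=0$ or $\bar\rho|_{G_{\lambda'}}=\eta\oplus\eta\omega$.

In the second case, choose a basis in which some element of $G_{\lambda'}$ separating the two characters is diagonal. Let $\mathfrak c$ be the ideal generated by the off-diagonal entries in the direction of $\omega^{-1}$. Then $\Hom_B(\mathfrak c,k)$ embeds in $H^1(G_{\lambda'},\omega^{-1})$, which has dimension $d$. So $\mathfrak c$ has $d$ generators. Modulo $\mathfrak c$ the representation is triangular, and $d$ further equations make each diagonal character trivial on wild inertia. These $3d$ elements generate the required ideal.

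In the first case, the special fibre of the framed local deformation ring is $A_1=k[[s_1,\dots,s_{4+4d}]]$, and it maps to $B$. The representation $\bar\rho|_{G_{\lambda'}}$ has a crystalline lift of regular weight \cite[Theorem 6.4.4]{EG}. The special fibre $A_0$ of the corresponding crystalline deformation ring is a quotient of $A_1$ of dimension $4+d$ \cite[Theorem 3.3.8]{Kis}. The representations over its finite quotients are killed by $\ell$ and are subquotients of crystalline lattices of bounded weights. By \cite[Theorem 1.1]{CL}, they are all trivial on one group $G^u_{\lambda'}$. Let $\mathfrak b$ be generated by the image of $\ker(A_1\to A_0)$. Then $Q/\mathfrak bQ$ is the quotient of $Q\widehat\otimes_kA_0$ by the $4+4d$ elements $s_j\otimes1-1\otimes s_j$. Its dimension is therefore at least $\dim Q+(4+d)-(4+4d)$.
\end{proof}

\section{Exactness and level lowering}

We now combine the two preceding sections and return to the Bianchi class $f$.

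\subsection{Exactness of the monodromy complex}

\begin{thm}\label{exact}
If $1\in R$, then the complex $\mathcal M^\bullet$ of \eqref{complex} is exact.
\end{thm}

\begin{proof}
Its terms have no $\ell$-torsion, so by Nakayama's lemma it suffices to treat $\bar{\mathcal M}=\mathcal M^\bullet/\ell$. All Ext groups below are taken over $\bar\Lambda$, with values in $\bar\Lambda$.

\emph{Codimension.} By Theorem~\ref{middle} and Lemma~\ref{gma}(ii), the cohomology of $\bar{\mathcal M}$ is killed by $I$. By the Artin--Rees lemma it is a subquotient of a sum of copies of $\bar M/I^n\bar M$ for some $n$. By Theorem~\ref{reducible} it has dimension at most $13$, that is, grade at least $4$.

\emph{Amplitude.} The terms of $\bar{\mathcal M}$ have projective dimension at most $2$. So $k\otimes^{\mathbf L}\bar{\mathcal M}$ lies in degrees $[-5,0]$. Its cohomology in degree $-5$ is the kernel of $\iota$ on
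\[
\Tor_2^{\bar\Lambda}(k,\bar M^-)=e^-H^1(\partial X_1,k)_\n\subseteq e^-\bH^1_\partial(k),
\]
and this vanishes by Lemma~\ref{ihara}. Hence $\bar{\mathcal M}$ is represented by a complex of finite free modules in degrees $[-4,0]$.

The dual complex lies in degrees $[0,4]$. By the bound on the grade, it has no cohomology below degree $4$. It is thus a single module in degree $4$, and that module has grade at least $4$ by the Auslander condition. Dualizing again shows that $\bar{\mathcal M}$ has only one cohomology group, namely $Q=\operatorname{coker}\kappa$. Moreover, $\Ext^j(Q)=0$ for $j\ne4$, and $Q=\Ext^4(\Ext^4(Q))$.

\emph{The Euler characteristic.} For a module of dimension at most $13$, let $\mu$ be the coefficient of degree $13$ in its Hilbert--Samuel polynomial. It is additive and nonnegative. Consider the spectral sequence
\[
E_1^{a,j}=\Ext^j(\bar{\mathcal M}^{-a})\ \Longrightarrow\ \Ext^{a+j}(Q),\qquad0\le a\le3,\quad0\le j\le2 .
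\]
By Lemma~\ref{homology}(ii), the terms in the rows $j=1,2$ have dimension at most $13$. Each of these rows has Euler characteristic zero for $\mu$, because $\bar M^+$ and $\bar M^-$ each occur twice, with opposite signs.

In the row $j=0$, the terms $E_2^{0,0}$ and $E_2^{1,0}$ survive to the limit, so they vanish. The term $E_2^{2,0}$ is a quotient of $E_2^{0,1}$. The latter is dual to the cokernel of $\kappa$ on $\bH^2_\partial(k)$, so it vanishes by Lemma~\ref{ihara}. Finally, $E_2^{3,0}$ is exhausted by differentials from the other rows, and so has dimension at most $13$. Comparing Euler characteristics gives
\[
\mu\bigl(\Ext^4(Q)\bigr)=-\mu\bigl(E_2^{3,0}\bigr).
\]
Both sides must be zero. So $\Ext^4(Q)$ has grade at least $5$, and $Q=\Ext^4(\Ext^4(Q))=0$.
\end{proof}

\begin{cor}\label{kernel}
The kernel of $x=x_1$ on $e\bH^1_\partial(\DD)$ is the old part for $\HH_1$.
\end{cor}

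\begin{proof}
If $1\notin R$, then $x=0$ and $\HH_1$ is a matrix algebra, so every class is old. Otherwise, split $\mathcal M^\bullet$ into two short exact sequences. All the modules in them have projective dimension at most $2$, so the functor $\Tor_2^\Lambda(C^\infty(K_\ell,\DD),-)$ is left exact on them. By Lemma~\ref{homology}(ii), the sequence
\[
0\longrightarrow e^-\bH^1_\partial(\DD)\xrightarrow{\ \iota\ }e^+\bH^1_\partial(\DD)\xrightarrow{\ x\ }e^+\bH^1_\partial(\DD)
\]
is exact. Since $x$ kills $e^-\bH^1_\partial(\DD)$, the assertion follows.
\end{proof}

\subsection{Old classes and component groups}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $h_1,\dots,h_n\in\bH^1(\DD)_\m$ be the values of $f$ under \eqref{values}. They are fixed by the Iwahori subgroups at $\p$ and $\bar\p$. By Ihara's lemma, an old class is a sum of the two degeneracy maps in a unique way, so this decomposition is equivariant away from $\p$. Hence $f$ is $\p$-old if and only if every $h_j$ is.

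Regard the $h_j$ as classes for $L$ which are constant in the factor $\mathbb G_m$. Choose $K$ and $m$ so that they are fixed by the intersection of $L$ with the level of $X_m$. In the induced module of Lemma~\ref{ihara}, extend them by zero outside the double coset of the identity. This gives classes $\tilde h_j\in e\bH^1_\partial(\DD)$. Extension by zero is $\HH_1$-equivariant and is split by evaluation at the identity. So $\tilde h_j$ is old if and only if $h_j$ is.

The Hecke algebra of $G$ acts on the $\tilde h_j$ through the Satake map and $\T^S\to A$, and $A$ acts faithfully on their span. Thus $\T$ acts on them through a homomorphism $\theta:\T\to A$ with
\[
\theta\circ\tr\boldsymbol\rho=\tr\rho+\tr\bigl(\rho^{c,\vee}\varepsilon^{-3}\bigr).
\]
It follows that $\theta(I)=0$ and $\theta\circ\mathsf a\cong\rho$. So inertia at $\p$ acts on $\rho$ through the monodromy operator $\theta(x)E_{12}$. Therefore $\rho$ is unramified at $\p$ if and only if $x$ kills every $\tilde h_j$. By Corollary~\ref{kernel}, this holds if and only if every $\tilde h_j$ is old.
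\end{proof}

\begin{proof}[Proof of Corollary~\ref{mazur}]
Apply Theorem~\ref{main} to a nonzero class killed by $\m$. It is $\p$-old, so $H^1(Y_U,\sigma)_\m\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{comp}]
We first check (H3). At an ordinary or multiplicative place above $\ell$, the module $E[\ell]$ has a stable line on which inertia acts by $\omega$, with unramified quotient. In the excluded extension the stable line is unique, so $\omega^2$ would be trivial on inertia. This is impossible for $\ell\geq5$ unramified. At a supersingular place, $E[\ell]$ is semisimple.

The reduction of $f_E$ has order $\ell^n$ in $H^1(Y_0(\mathfrak N),\Z/\ell^n)$. After extending scalars to $\OO$, we have $A=\OO/\ell^n$, and $\rho$ is the dual of $E[\ell^n]$. By Tate's uniformization, $\rho$ is unramified at $\p$ exactly when $\ell^n$ divides the valuation of the Tate parameter, which is $\#\Phi_\p(E)$. Theorem~\ref{main} completes the proof.
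\end{proof}

\end{document}
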